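\documentclass[12pt,a4paper,abstract=true]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\Sg}{\varSigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\supp}{\operatorname{supp}}
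\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Emb}{\operatorname{Emb}}

\title{Critical submanifolds of the tangent-point energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We regularize the volume of embedded submanifolds by the tangent-point energy and study the critical points of the resulting functional.
We prove the Palais--Smale condition and set up a min-max theory in every dimension $n$, in every codimension, and for all exponents $p>2n$.
It follows that for each $n\ge3$ there are infinitely many critical hyperspheres in $\R^{n+1}$ that are isotopic to the round one.
In $\R^3$ we find exponentially many unknotted critical surfaces of genus $g$ whose energy exceeds the minimum by a factor that tends to infinity with $g$.
\end{abstract}

\section{Introduction}\label{sec:intro}

A self-repulsive energy promises to turn a topological task into an analytic one.
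A tangled curve or surface is pushed downhill, and the energy keeps it from passing through itself while it relaxes to a canonical shape.
Whether this works depends on the critical points of the energy.
Ever since the study of the M\"obius energy by Freedman, He, and Wang \cite{FHW}, it has been asked whether an unknotted object can be critical without being a minimizer.
In this paper we address this question for the \emph{tangent-point energy} of $n$-dimensional submanifolds of $\R^m$ with prescribed volume.
For surfaces in $\R^3$ this is the energy behind the untangling algorithm of \cite{RS}.

We first recall what is known.
Minimizers are well understood.
They exist in every isotopy class by the work of Strzelecki and von der Mosel \cite{SvdM} and of Kolasi\'nski, Strzelecki, and von der Mosel \cite{KSvdM}; see also the survey \cite{survey}.
Very recently, circles and round hyperspheres were identified as the unique minimizers of wide ranges of tangent-point energies \cite{DD,DvdM}.
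Beyond minimizers, the available results concern curves.
One line of work produces critical knots by symmetry \cite{GvdM,GRvdM}.
Another one establishes the Palais--Smale condition \cite{FSSvdM} and the convergence of gradient flows \cite{DF}.
It requires an energy whose leading term lives on a Hilbert space, which excludes the classical tangent-point energy.
In higher dimensions, the closest results are those of Nabutovsky \cite{Nab} for $n\ge5$ and of Lishak and Nabutovsky \cite{LN} for $n=4$.
They found infinitely many non-round hyperspheres that locally minimize a different functional, the ratio of size to reach.
Their method rests on presentations of the trivial group that are hard to recognize.
It can presumably be adapted to other energies in those dimensions, but it is not available for $n\le3$.
We know of no earlier proof that the tangent-point energy has a non-minimizing critical point in any dimension $n\ge2$.

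Our approach comes from inverse obstacle scattering.
Schumacher, R\"onsch, Hohage, and Wardetzky \cite{SRHW} add the tangent-point energy $\cE$ to a data misfit in order to make its sublevel sets compact within isotopy classes.
They analyze $\cE$ through a formula that transfers its integrand to a fixed reference manifold.
We apply the same regularization to the volume, and we use the same formula.
Two obstacles stand between this and a critical point theory:
\begin{enumerate}
\item Sublevel sets are compact only in the $C^1$-topology, in which $\cE$ is not continuous.
\item For $n\ge2$ there is no arclength parameterization. Unparameterized submanifolds of finite energy have natural charts, but the transition maps are not differentiable.
\end{enumerate}
The formula from \cite{SRHW} shows that $\cE$ is convex up to coefficients that depend only on first derivatives.
This allows us to decrease the energy by deformations that are merely continuous in $C^1$, which removes both obstacles.
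We obtain the following results for all $p>2n$:
\begin{enumerate}
\item The Palais--Smale condition holds, and so does a Lusternik--Schnirelmann theorem, in every dimension and codimension (Theorems~\ref{thm:PS} and~\ref{thm:LS}).
\item For every $n\ge3$ there are infinitely many critical hyperspheres isotopic to the round one. Their energies are unbounded, and their number grows at least linearly with the regularized volume (Theorem~\ref{thm:spheres}).
\item For all large $g$ there are at least $2.9^g$ unknotted critical surfaces of genus $g$ in $\R^3$ that are not minimizers (Theorem~\ref{thm:genus}).
\end{enumerate}
The second result draws on Watanabe's disproof of the four-dimensional Smale conjecture \cite{Wat}.
We do not settle the question for spheres and tori in $\R^3$; see Remark~\ref{rem:open}.

We describe the space of submanifolds in Section~\ref{sec:spaces} and the energy in Section~\ref{sec:TP}.
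The min-max theory is developed in Section~\ref{sec:minmax}, and critical hypersurfaces are constructed in Section~\ref{sec:examples}.
Two auxiliary lemmas are proved in the appendices.

\section{Spaces of submanifolds}\label{sec:spaces}

Let $1\le n<m$, and let $\cM$ be the set of compact, connected, $n$-dimensional $C^1$-submanifolds of $\R^m$ without boundary.
For $\Sg\in\cM$ we write $N_\Sg(\xi)$ for the orthogonal projector onto the normal space at $\xi$.
We define the distance between two elements of $\cM$ as the Hausdorff distance between their sets of pairs $(\xi,N_\Sg(\xi))$ plus the absolute difference of their volumes $\cH^n(\Sg)$.
All topological notions on $\cM$ refer to this metric.
The path components of $\cM$ are the \emph{isotopy classes}, and $\cX$ will always denote one of them.

\subsection{Graph charts}

Let $\Sg_0\in\cM$.
Whitney's smoothing construction \cite{Whitney} provides a smooth submanifold $M\in\cM$, a smooth field of linear subspaces $F_x$ complementary to $T_xM$, and a number $\varrho>0$ with two properties.
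First, $(x,z)\mapsto x+z$ maps $\{(x,z) : x\in M,\ z\in F_x,\ |z|<\varrho\}$ diffeomorphically onto an open tube.
Second, $\Sg_0=f_0(M)$ for a \emph{graph map} $f_0$.
By a graph map we mean a map $f=\id+u$ with $u\in C^1(M;\R^m)$, $u(x)\in F_x$, and $|u(x)|<\varrho$.

Every graph map is an embedding whose tangent space at $x$ is complementary to $F_x$.
Conversely, a submanifold close to $\Sg_0$ lies in the tube and is transversal to its fibers.
So it covers $M$, and its volume forces the covering to have one sheet.
Hence $f\mapsto f(M)$ is a homeomorphism from the convex set of graph maps, with the $C^1$-norm, onto an open neighborhood of $\Sg_0$.
We call it a \emph{graph chart}.

\subsection{Homotopy properties}\label{sec:homotopy}

Graph charts are local sections of the map that sends a $C^1$-embedding to its image.
This map is therefore a principal bundle for the group of $C^1$-diffeomorphisms, and the same holds in the smooth category.
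By smooth approximation and the five lemma, the smooth members of $\cX$, with the $C^\infty$-topology, form a space that is weakly equivalent to $\cX$.

The group $SO(m)$ acts continuously on $\cX$.
Its \emph{orbits} are compact manifolds of dimension at most $\dim SO(m)$.

\begin{definition}
A subset of $\cX$ is \emph{small} if its inclusion into $\cX$ is homotopic to a map into a finite union of orbits.
The \emph{index} $\ind(A)$ of $A\subset\cX$ is the least number of small, relatively open sets that cover $A$.
\end{definition}

This is a category in the sense of Clapp and Puppe \cite{CP}.
Graph charts are contractible, so compact sets have finite index.
If the inclusion of $A$ is homotopic to a map into $A'$, then $\ind(A)\le\ind(A')$, as one sees by pulling back a cover.

\begin{lemma}\label{lem:orbit}
Every finite union $K$ of orbits has a small open neighborhood.
\end{lemma}
\begin{proof}
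Both $K$ and $\cX$ are metrizable manifolds modeled on Banach spaces, hence absolute neighborhood retracts \cite{PalaisH}.
Let $r\colon V\to K$ be a neighborhood retraction.
Consider the map into $\cX$ that is the inclusion on $V\times\{0\}$, equals $r$ on $V\times\{1\}$, and is the projection on $K\times[0,1]$.
It extends to a neighborhood of its domain in $V\times[0,1]$.
This neighborhood contains $V'\times[0,1]$ for some open $V'\supset K$.
\end{proof}

\section{The tangent-point energy}\label{sec:TP}

Fix $p>2n$.
The tangent-point energy of $\Sg\in\cM$ is
\begin{equation}\label{eq:E}
\cE(\Sg):=\int_\Sg\int_\Sg\frac{|N_\Sg(\xi)(\eta-\xi)|^p}{|\eta-\xi|^{2p}}\,d\cH^n(\eta)\,d\cH^n(\xi).
\end{equation}
It satisfies $\cE(\lambda\Sg)=\lambda^{2n-p}\cE(\Sg)$.
With $b(\Sg)$ denoting the barycenter, we study the regularized volume and its sublevel sets
\[
\cJ(\Sg):=\cH^n(\Sg)+\cE(\Sg)+|b(\Sg)|^2,
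\qquad
\cX^c:=\{\Sg\in\cX:\cJ(\Sg)\le c\}.
\]
The last term of $\cJ$ only serves to remove translations.

\subsection{Compactness of sublevel sets}

We rely on the following facts from \cite[Theorem~1.4]{SvdM} and \cite[Theorems~2--4, Lemma~4.10]{KSvdM}; see also \cite[Section~3.1]{SRHW}.

\begin{theorem}[Compactness]\label{thm:compact}
Let $E<\infty$.
\begin{enumerate}
\item There are $r,\theta>0$ such that $\cH^n(\Sg\cap B(\xi,r))\ge\theta$ whenever $\Sg\in\cM$, $\cE(\Sg)\le E$, and $\xi\in\Sg$.
\item Let $\Sg_k\in\cM$ lie in a fixed ball and satisfy $\cE(\Sg_k)\le E$. After passing to a subsequence, there are $\Sg\in\cM$ with $\cE(\Sg)\le\liminf\cE(\Sg_k)$ and $C^1$-diffeomorphisms $\varPsi_k$ of $\R^m$ with $\varPsi_k(\Sg)=\Sg_k$ and $\varPsi_k\to\id$ in $C^1$.
\end{enumerate}
\end{theorem}

By the first statement and connectedness, a bound on $\cJ$ bounds the diameter.
It also bounds the barycenter.
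Thus, by the second statement, the sublevel sets of $\cJ$ in $\cM$ are compact, and so is each $\cX^c$.

\subsection{The energy in a chart}\label{sec:chart}

Let $\Sg_0=f_0(M)$ have finite energy, where $f_0$ is a graph map.
For a $C^1$-embedding $f\colon M\to\R^m$ and $w\in C^1(M;\R^m)$ we follow \cite{SRHW} and put
\[
\cD_fw:=dw\,(df)^\dagger,
\qquad
\cR_fw(x,y):=\frac{w(y)-w(x)-\cD_fw(x)\,(f(y)-f(x))}{|f(y)-f(x)|^2},
\]
where $\dagger$ denotes the pseudoinverse.
We abbreviate $\cR:=\cR_{\id}$ and work in the Banach space
\[
X:=\{w\in C^1(M;\R^m):\cR w\in L^p(M\times M)\},
\qquad
\|w\|_X:=\|w\|_{C^1}+\|\cR w\|_{L^p}.
\]
This is the energy space $W^{2-n/p,p}$ of Blatt \cite{Blatt}, but we will not need this identification.
Let $\varLambda_f(x,y):=|y-x|/|f(y)-f(x)|$.
Since $\cD_fw\,\cD_{\id}f=\cD_{\id}w$, expanding the definitions gives the transfer formula of \cite[Section~3.6]{SRHW}:
\begin{equation}\label{eq:transfer}
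\cR_fw(x,y)=\varLambda_f(x,y)^2\,\big(\cR w(x,y)-\cD_fw(x)\,\cR f(x,y)\big).
\end{equation}
Write $N_f(x):=N_{f(M)}(f(x))=I-\cD_ff(x)$, and let $J_f$ be the Jacobian of $f$.
The integrand of \eqref{eq:E} is $|\cR_ff|^p$, so the case $w=f$ of \eqref{eq:transfer} yields
\begin{equation}\label{eq:rep}
\cE(f)=\|A_f\,\cR f\|_{L^p}^p,
\qquad
A_f(x,y):=\varLambda_f(x,y)^2\,\big(J_f(x)J_f(y)\big)^{1/p}\,N_f(x).
\end{equation}
Here and below we write $\cE(f)$ and $\cJ(f)$ for the values at $f(M)$.

\begin{lemma}\label{lem:chart}
There are an open ball $\cB\subset C^1(M;\R^m)$ around $f_0$, consisting of embeddings, and a constant $C$ such that:
\begin{enumerate}
\item The map $\cB\to L^\infty$, $f\mapsto A_f$, is smooth. It is bounded, and so are its first two derivatives.
\item If $f\in\cB$ and if $w\in C^1(M;\R^m)$ satisfies $w(x)\in F_x$ for all $x$, then
\begin{equation}\label{eq:coercive}
|\cR w|\le C\,\big(|A_f\,\cR w|+\|w\|_{C^1}\big)\quad\text{pointwise.}
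\end{equation}
\item Graph maps in $\cB$ with a common energy bound form a bounded subset of $X$.
\item The functional $\cJ$ is of class $C^2$ on $\cB\cap X$. Its first two derivatives are bounded on subsets that are bounded in $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
The matrix $A_f(x,y)$ is a smooth function of $(f(y)-f(x))/|y-x|$, $df(x)$, and $df(y)$.
These quantities depend linearly and boundedly on $f\in C^1$.
For $f$ near $f_0$ they stay in a compact set on which the first is nonzero and the other two are injective.
This proves the first claim.

Let $Q(x)$ be the orthogonal projector onto $F_x^\perp$.
Since $Qw=0$, we have
\[
0=\cR(Qw)(x,y)=Q(x)\,\cR w(x,y)+\cR Q(x,y)\,w(x)+\frac{(Q(y)-Q(x))(w(y)-w(x))}{|y-x|^2}.
\]
As $Q$ is smooth, $\cR Q$ is bounded, so $|Q(x)\,\cR w(x,y)|\le C\|w\|_{C^1}$.
The kernels of $Q(x)$ and $N_{f_0}(x)$ are complementary.
After shrinking $\cB$, we therefore have $|z|\le C(|N_f(x)z|+|Q(x)z|)$ for all $z\in\R^m$.
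The scalar factors in $A_f$ are bounded away from zero, and \eqref{eq:coercive} follows.

The third claim follows from \eqref{eq:rep} and from \eqref{eq:coercive} with $w=f-\id$, because $\cR\id$ is bounded.
For the last claim, note that $f\mapsto A_f\cR f$ is smooth from $\cB\cap X$ to $L^p$ and that $\|\cdot\|_{L^p}^p$ is of class $C^2$ since $p>2$.
In both cases the first two derivatives are bounded on bounded sets.
Volume and barycenter are smooth functions on $\cB$ whose first two derivatives are bounded.
\end{proof}

\subsection{Critical points}

We measure a variation $w$ of $f\in\cB\cap X$ by
\[
\|w\|_f:=\|w\|_{L^\infty}+\|\cD_fw\|_{L^\infty}+\Big(\int_M\int_M|\cR_fw|^p\,J_f(x)J_f(y)\,dx\,dy\Big)^{1/p}.
\]
By \eqref{eq:transfer}, this norm is equivalent to $\|w\|_X$, uniformly for $f$ in bounded subsets of $\cB\cap X$.
Both $\|w\|_f$ and $D\cJ(f)\,w$ depend only on $\Sg=f(M)$ and on the vector field $w\circ f^{-1}$ along $\Sg$.
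So the \emph{slope}
\[
|\partial\cJ|(\Sg):=\sup\{D\cJ(f)\,w:\|w\|_f\le1\}
\]
does not depend on the chart.
We call a submanifold of finite energy \emph{critical} if its slope vanishes.

Let $\Sg$ be critical.
Testing with translations gives $b(\Sg)=0$.
Hence $D\cE=-D\cH^n$, that is, $\Sg$ is a critical point of $\cE$ under a volume constraint.
Testing with dilations gives $(p-2n)\,\cE(\Sg)=n\,\cH^n(\Sg)$.
Consequently, the scale-invariant energy satisfies
\begin{equation}\label{eq:scale}
\cE(\Sg)\,\cH^n(\Sg)^{(p-2n)/n}=C(n,p)\,\cJ(\Sg)^{(p-n)/n}.
\end{equation}
It follows that similar critical submanifolds have the same value of $\cJ$ and differ by an element of $O(m)$.
Conversely, every volume-constrained critical point of $\cE$ becomes critical for $\cJ$ after a translation and a dilation.

\subsection{Loss of energy in the limit}

The next lemma is the core of the theory.
It says that energy which is lost in a $C^1$-limit can be released by moving straight towards that limit.

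\begin{lemma}\label{lem:gap}
Let $f_k$ be graph maps with $f_k\to f_0$ in $C^1$ and $\sup_k\cJ(f_k)<\infty$. Then
\begin{equation}\label{eq:gap}
D\cJ(f_k)\,(f_0-f_k)\le\cJ(f_0)-\cJ(f_k)+o(1).
\end{equation}
If $\limsup\cJ(f_k)\le\cJ(f_0)$, then $f_k\to f_0$ in $X$.
\end{lemma}
\begin{proof}
The volume and barycenter terms contribute $o(1)$ to both sides of \eqref{eq:gap}, so it suffices to treat $\cE$.
By Lemma~\ref{lem:chart}, the sequence $f_k$ is bounded in $X$.
With $g_k:=A_{f_k}\cR f_k$ we have
\begin{align*}
D\cE(f_k)\,(f_0-f_k)
&=p\iint|g_k|^{p-2}\big\langle g_k,\ A_{f_k}\cR f_0-g_k\big\rangle\\
&\quad+p\iint|g_k|^{p-2}\big\langle g_k,\ \big(DA_{f_k}(f_0-f_k)\big)\,\cR f_k\big\rangle.
\end{align*}
The second term is $O(\|f_k-f_0\|_{C^1})$.
By convexity, the first one is at most $\|A_{f_k}\cR f_0\|_{L^p}^p-\|g_k\|_{L^p}^p$.
Since $A_{f_k}\to A_{f_0}$ uniformly, this equals $\cE(f_0)-\cE(f_k)+o(1)$.

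The functions $g_k$ are bounded in $L^p$ and converge to $g_0$ pointwise off the diagonal, so they converge weakly.
If $\limsup\cJ(f_k)\le\cJ(f_0)$, then $\limsup\|g_k\|_{L^p}\le\|g_0\|_{L^p}$, and the convergence is strong by uniform convexity.
Therefore $A_{f_k}\cR(f_k-f_0)=g_k-A_{f_k}\cR f_0\to0$ in $L^p$.
Now \eqref{eq:coercive} with $w=f_k-f_0$ completes the proof.
\end{proof}

\section{Min-max theory}\label{sec:minmax}

\subsection{The Palais--Smale condition}

\begin{theorem}[Palais--Smale condition]\label{thm:PS}
Let $\Sg_k\in\cM$ satisfy $\sup_k\cJ(\Sg_k)<\infty$ and $|\partial\cJ|(\Sg_k)\to0$.
Then a subsequence converges to a critical submanifold $\Sg_0$.
In a graph chart around $\Sg_0$, it converges in the norm of the energy space $X$.
\end{theorem}
\begin{proof}
By compactness we may assume that $\Sg_k\to\Sg_0$ with $\cJ(\Sg_0)<\infty$.
In a graph chart we have $f_k\to f_0$ in $C^1$, and $f_k$ is bounded in $X$.
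So the norms $\|\cdot\|_{f_k}$ are uniformly equivalent to $\|\cdot\|_X$, and $D\cJ(f_k)\to0$ in the dual of $X$.
Hence the left-hand side of \eqref{eq:gap} tends to zero, which gives $\limsup\cJ(f_k)\le\cJ(f_0)$.
By Lemma~\ref{lem:gap}, $f_k\to f_0$ in $X$.
Since $D\cJ$ is continuous, $D\cJ(f_0)=0$.
\end{proof}

\subsection{Deformation of sublevel sets}

Let $K_c$ be the set of critical $\Sg\in\cX$ with $\cJ(\Sg)=c$.
The classical theory \cite{PalaisLS} would now use a pseudo-gradient flow, for which we lack a differentiable structure.
Instead we compose finitely many local deformations, as is done for continuous functionals in \cite{CDM}.
Lemma~\ref{lem:gap} makes up for the missing continuity of $\cJ$.

\begin{proposition}[Deformation]\label{prop:def}
Let $c\in\R$, and let $V\subset\cX$ be an open set containing $K_c$.
Then there is an $\eps>0$ such that the inclusion of $\cX^{c+\eps}\setminus V$ into $\cX$ is homotopic to a map into $\cX^{c-\eps}$.
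\end{proposition}
\begin{proof}
We first work near a single point $\Sg_0=f_0(M)$ of $\cX^c\setminus V$.
If $\cJ(\Sg_0)<c$, put $v:=0$.
Otherwise $\Sg_0$ is not critical, and we choose $v\in X$ with $D\cJ(f_0)\,v=-1$.
We claim that there are $\delta>0$ and an open neighborhood $W$ of $\Sg_0$ in the chart such that all graph maps $f$ with $f(M)\in W$ and $|\cJ(f)-c|\le2\delta$ satisfy
\begin{equation}\label{eq:descent}
D\cJ(f)\,(f_0-f+v)\le-2\delta .
\end{equation}
If this fails, there are graph maps $f_k\to f_0$ in $C^1$ with $\cJ(f_k)\to c$ and
\[
\liminf_{k\to\infty}D\cJ(f_k)\,(f_0-f_k+v)\ge0 .
\]
In the case $\cJ(f_0)<c$ this contradicts \eqref{eq:gap}.
In the case $\cJ(f_0)=c$, Lemma~\ref{lem:gap} gives $f_k\to f_0$ in $X$, so the limit is $-1$.
This proves the claim.

Shrink $W$ so that its graph maps lie in the ball with the center of $\cB$ and half its radius.
For $\Sg=f(M)\in W\cap\cX^{c+\delta}$ put
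\[
h(\Sg,t):=\big(f+t\,(f_0-f+v)\big)(M).
\]
The maps $f$ that occur here are bounded in $X$.
So there is a $\tau>0$ such that $h$ is well defined and continuous for $0\le t\le\tau$, and Lemma~\ref{lem:chart} gives a Taylor expansion with uniform constants.
If $\cJ(\Sg)\ge c-2\delta$, then \eqref{eq:descent} implies $\cJ(h(\Sg,t))\le\cJ(\Sg)-2\delta t+Ct^2$.
Otherwise $\cJ(h(\Sg,t))\le c-2\delta+Ct$.
After decreasing $\tau$, we have in both cases
\begin{equation}\label{eq:local}
\cJ(h(\Sg,t))\le\max\{\cJ(\Sg)-\delta t,\ c-\delta\}.
\end{equation}

Now cover the compact set $\cX^c\setminus V$ by finitely many such neighborhoods $W_1,\dots,W_k$, with deformations $h_1,\dots,h_k$.
Inequality \eqref{eq:local} persists when $\delta$ is decreased, so we may use one $\delta$ for all of them.
The compact sets $\cX^{c+\eps}\setminus V$ decrease to $\cX^c\setminus V$ as $\eps\searrow0$.
Hence there is an $\eps_0\in(0,\delta]$ such that the $W_i$ cover $Y:=\cX^{c+\eps_0}\setminus V$.
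Let $\chi_i$ be a partition of unity on $Y$ with $\supp\chi_i\subset W_i$.
Starting from $\eta_0(\Sg,t):=\Sg$, define
\[
\eta_i(\Sg,t):=
\begin{cases}
h_i\big(\eta_{i-1}(\Sg,t),\,t\chi_i(\Sg)\big), & \Sg\in\supp\chi_i,\\
\eta_{i-1}(\Sg,t), & \text{otherwise.}
\end{cases}
\]
We show by induction that $\eta_i$ is defined and continuous on $Y\times[0,\tau_i]$ for some $\tau_i>0$, that $\eta_i(\cdot,0)$ is the inclusion, and that
\begin{equation}\label{eq:global}
\cJ(\eta_i(\Sg,t))\le\max\Big\{\cJ(\Sg)-\delta t\sum_{j\le i}\chi_j(\Sg),\ c-\delta\Big\}.
\end{equation}
Suppose that this holds for $i-1$.
Then $\eta_{i-1}$ has values in $\cX^{c+\delta}$.
By compactness, it maps $\supp\chi_i\times[0,\tau_i]$ into $W_i$ if $\tau_i$ is small.
So $\eta_i$ is defined and continuous, and \eqref{eq:global} follows from \eqref{eq:local}.
Finally, $\eta_k$ is the desired homotopy for $\eps:=\min\{\eps_0,\delta\tau_k/2\}$.
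\end{proof}

\subsection{Counting critical points}

\begin{theorem}[Lusternik--Schnirelmann property]\label{thm:LS}
For every isotopy class $\cX$ and every $E<\infty$, the set $\cX^E$ contains at least $\ind(\cX^E)$ pairwise non-similar critical submanifolds.
If $\ind(\cX^E)\to\infty$ as $E\to\infty$, then the critical values of $\cJ$ on $\cX$ are unbounded.
\end{theorem}
\begin{proof}
The function $\iota(c):=\ind(\cX^c)$ is finite and nondecreasing, and $\iota(0)=0$.
If $K_c$ is empty, then Proposition~\ref{prop:def} with $V=\emptyset$ shows that $\iota$ is constant near $c$.
This proves the second statement.

For the first statement we may assume that $\cX^E$ contains only finitely many critical orbits, because each similarity class contains at most two of them.
Let $c\le E$ be a critical value.
By Lemma~\ref{lem:orbit}, $K_c$ has a small open neighborhood $V'$.
Choose an open set $V\supset K_c$ with $\overline V\subset V'$, and take $\eps$ from Proposition~\ref{prop:def}.
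The set $\cX^{c+\eps}$ is covered by $V'$ and by $\cX^{c+\eps}\setminus\overline V$, and the latter has index at most $\iota(c-\eps)$.
Hence $\iota(c+\eps)\le\iota(c-\eps)+1$.
So there are at least $\iota(E)$ critical values in $[0,E]$.
By \eqref{eq:scale}, they belong to non-similar submanifolds.
\end{proof}

\section{Critical hypersurfaces}\label{sec:examples}

From now on $m=n+1$.
The positive constants $c$ and $C$ depend only on $n$ and $p$.

\subsection{Spherical examples}\label{sec:spheres}

\begin{theorem}[Critical hyperspheres]\label{thm:spheres}
Let $n\ge3$ and $p>2n$, and let $\cX$ be the isotopy class of the round sphere in $\R^{n+1}$.
Then the critical values of $\cJ$ on $\cX$ are unbounded.
For every $k\in\mathbb N$, the set $\cX^{Ck}$ contains at least $k$ pairwise non-similar critical hyperspheres.
\end{theorem}

The topological input is a family of spheres that varies only inside a fixed ball.
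Let $U\subset\R^{n+1}$ be the open unit ball, and let $H:=\{x_{n+1}\le0\}$.
We call a compact convex body $B$ with $C^1$-boundary \emph{flat-topped} if $B\cap U=H\cap U$.
The following lemma is proved in Appendix~\ref{app:family}.

\begin{lemma}\label{lem:family}
For $n\ge3$ there are an even number $d\ge2$, a class $\omega\in H^d(\cX;\Q)$, and a $C^\infty$-continuous family $(\varGamma_z)_{z\in S^d}$ of hypersurfaces in $U$ with the following properties.
Each $\varGamma_z$ agrees with $\partial H$ outside a fixed compact subset of $U$, and $\varGamma_{z_0}=\partial H\cap U$ for a base point $z_0$.
For every flat-topped $B$, the map
\[
a_B\colon S^d\to\cX,\qquad a_B(z):=(\partial B\setminus U)\cup\varGamma_z,
\]
satisfies $a_B^*\,\omega\ne0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
Let $B_k$ be the closed $2$-neighborhood of the box $[-1,3k]\times[-1,1]^{n-1}\times\{-2\}$.
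For $i=0,\dots,k-1$, the translate $B_k-3ie_1$ is flat-topped.
Replacing the flat disk in each ball $U+3ie_1$ by a translate of some $\varGamma_z$ defines a continuous map
\[
\varPhi_k\colon(S^d)^k\to\cX .
\]
Its values are assembled from one compact family of $C^{1,1}$-pieces, independent of $k$.
Hence the integrand of \eqref{eq:E} is at most $C\min\{1,|\eta-\xi|^{-p}\}$, and each slab $\{j\le x_1\le j+1\}$ contains a volume of at most $C$.
Summing over the slabs gives $\cH^n+\cE\le Ck$.
Moving the barycenters to the origin does not change the homotopy class, so we may assume that $\varPhi_k$ maps into $\cX^{Ck}$.

Let $\omega_1,\dots,\omega_k$ be the generators of $H^d((S^d)^k;\Q)$ that come from the factors.
By Lemma~\ref{lem:family}, we have $\varPhi_k^*\,\omega=\sum_i\lambda_i\omega_i$ with all $\lambda_i\ne0$.
Since $d$ is even,
\[
\varPhi_k^*\,\omega^k=k!\,\lambda_1\cdots\lambda_k\;\omega_1\cdots\omega_k\ne0 .
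\]
So $\omega^k$ does not vanish on $\cX^{Ck}$.
Fix $l$ with $ld>\dim SO(n+1)$.
Then $\omega^l$ vanishes on finite unions of orbits and thus on small sets.
By the relative cup product, $\omega^{lj}$ vanishes on every set of index $j$.
Therefore $\ind(\cX^{Ck})>k/l$.
It remains to replace $k$ by $lk$ and to apply Theorem~\ref{thm:LS}.
\end{proof}

\subsection{Examples of higher genus}\label{sec:genus}

Now let $n=2$ and $p>4$.
A \emph{trivial handle} is a thin tube attached along a short arc that is parallel to the surface.
Up to isotopy, the result does not depend on the position of the arc or on the side on which it lies.
Let $\cX_g$ be the isotopy class of a sphere with $g$ trivial handles, that is, the class of unknotted surfaces of genus $g$.

In $\R^3$ we obtain critical points from the compactness of sublevel sets and from Palais' principle of symmetric criticality \cite{PalaisS}.
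Mirror symmetry has been used in \cite{KKMS} to construct many minimal surfaces of a given genus.
Here it is the nesting of the curves in the mirror that distinguishes our surfaces.
Let $t_j$ be the number of unlabeled rooted trees with $j$ vertices.
By Otter's theorem \cite{Otter}, $t_j^{1/j}\to2.9557\ldots$

\begin{theorem}[Unknotted critical surfaces]\label{thm:genus}
For $g\ge2$, the class $\cX_g$ contains at least $t_{g+2}/3$ pairwise non-similar critical surfaces.
For all sufficiently large $g$, it contains at least $2.9^g$ pairwise non-similar critical surfaces with
\[
\cJ\ge c\,g^{1+\beta},\qquad\beta:=\frac{p-4}{2p-6}>0,
\]
whereas $\min_{\cX_g}\cJ\le Cg$.
\end{theorem}
\begin{proof}
Let $\sigma$ be the reflection in the plane $P=\{x_3=0\}$, and let $\Sg\in\cX_g$ be invariant under $\sigma$.
At a point of $\Sg\cap P$, the tangent plane is either $P$ or orthogonal to $P$.
In the first case, $\Sg$ is locally a $\sigma$-invariant graph over $P$, so it locally coincides with $P$.
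The set of such points is thus open and closed in $\Sg$, hence empty.
So $\Sg$ meets $P$ orthogonally in finitely many circles.
These define a rooted tree: its vertices are the components of $P\setminus\Sg$, its edges are the circles, and its root is the unbounded component.
By transversality, the tree is a locally constant function of the invariant surface $\Sg$.

Every rooted tree $T$ with $g+1$ edges occurs for a smooth invariant surface in $\cX_g$.
Indeed, a round sphere realizes the tree with one edge.
To add a leaf at a given vertex, choose a circle that bounds the corresponding component of $P\setminus\Sg$.
Attach a symmetric trivial handle with one foot just above and one foot just below this circle, crossing $P$ once inside that component.
This creates one small circle and raises the genus by one.

The invariant surfaces in $\cX_g$ with tree $T$ form a closed set, so $\cJ$ attains its minimum on this set at some $\Sg_T$.
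Let $v$ be a vector field of finite norm along $\Sg_T$, and put $v^\sigma:=\sigma\circ v\circ\sigma$.
Small variations in the direction $v+v^\sigma$ preserve the symmetry and the tree, so $D\cJ\,(v+v^\sigma)=0$.
The invariance of $\cJ$ gives $D\cJ\,v=D\cJ\,v^\sigma$.
Hence $\Sg_T$ is critical.

The symmetry group of $\Sg_T$ in $O(3)$ is finite, since a surface of genus $g\ge2$ admits no nontrivial circle action.
Its reflections generate a finite reflection group of rank at most three, so they fall into at most three conjugacy classes.
Conjugate reflections define the same tree.
Thus at most three of the surfaces $\Sg_T$ lie in one similarity class, which proves the first statement.

Next let $j:=\lfloor g/200\rfloor$.
Consider the trees that consist of a path of $2j$ edges starting at the root, followed by an arbitrary rooted tree.
There are $t_{g+2-2j}$ of them.
Since $2.955^{0.99}>2.92$, this number exceeds $3\cdot2.9^g$ for large $g$.
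The corresponding surfaces meet $P$ in at least $2j$ nested circles, so Lemma~\ref{lem:nested} below gives $\cJ(\Sg_T)\ge c\,g^{1+\beta}$.
For the upper bound, attach a trivial handle to each of the $g$ flat disks of the body $B_g$ from Section~\ref{sec:spheres}.
The estimate given there yields $\min_{\cX_g}\cJ\le Cg$.
\end{proof}

The remaining estimate uses the local scale of a surface $\Sg\subset\R^3$.
Let $\nu$ be its outer unit normal, and let $\rho(\xi)$ be the supremum of all $r$ for which the set $\nu(\Sg\cap B(\xi,r))$ has diameter at most $1/10$.
The function $\rho$ is positive, finite, and $1$-Lipschitz.

Let $r\le\rho(\xi)$.
Consecutive crossings of a line with $\Sg$ have opposite orientations, so a line parallel to $\nu(\xi)$ meets $\Sg\cap B(\xi,r)$ at most once.
Hence $\Sg\cap B(\xi,r)$ contains a graph of slope at most $1/5$ over the tangential disk of radius $r/2$, and this graph contains $\Sg\cap B(\xi,r/2)$.
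We call it a \emph{patch}.
In Appendix~\ref{app:local} we show that
\begin{equation}\label{eq:quantum}
\cE\big(\Sg\cap B(\xi,12\rho(\xi))\big)\ge c\,\rho(\xi)^{4-p},
\end{equation}
where the left-hand side is the integral \eqref{eq:E} restricted to the indicated set.

\begin{lemma}\label{lem:nested}
Suppose that $\Sg\subset\R^3$ meets a plane $P$ orthogonally and that $Z:=\Sg\cap P$ contains $2j$ nested circles, where $j\ge C$.
Then $\cJ(\Sg)\ge c\,j^{1+\beta}$.
\end{lemma}
\begin{proof}
Write $\cJ:=\cJ(\Sg)$.
A patch centered at $\xi\in Z$ meets $P$ in a single arc.
So all other circles have distance at least $\rho(\xi)/2$ from $\xi$, and $Z\cap B(\xi,r)$ has length at most $Cr$ for $r\le\rho(\xi)/2$.
By \eqref{eq:quantum} and bounded overlap of balls, we have:
\begin{equation}\label{eq:count}
\text{an $r/4$-separated subset of $\{\rho\le r\}$ has at most $C\cJ r^{p-4}$ elements.}
\end{equation}
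Consequently, $Z\cap\{r/2<\rho\le r\}$ has length at most $C\cJ r^{p-3}$.
A $1/4$-separated subset of $\{\rho>1\}$ has at most $C\cH^2(\Sg)$ elements, so $Z\cap\{\rho>1\}$ has length at most $C\cJ$.
Summing over dyadic $r\le1$ gives $\cH^1(Z)\le C\cJ$.

Let $L$ be the diameter of the $j$-th nested circle, counted from the outside.
Each of the $j$ outer circles has length at least $L$, so $L\le C\cJ/j$.
Choose one point on each of the $j$ inner circles, and let $0<r\le1$.
The chosen points with $\rho>r$ are $r/2$-separated and lie in a planar disk of radius $L$.
The others can be counted by applying \eqref{eq:count} at the scales $r,r/2,r/4,\dots$
With $\lambda:=\max\{1,\cJ/j\}$ we obtain
\[
j\le C\,(\lambda/r)^2+C\lambda\,j\,r^{p-4}.
\]
Choose $r=c\,\lambda^{-1/(p-4)}$ so that the last term is at most $j/2$.
Then $j\le C\lambda^{1/\beta}$.
For large $j$ this forces $\lambda=\cJ/j$, and the claim follows.
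\end{proof}

\begin{remark}\label{rem:open}
It remains open whether there are non-minimizing critical spheres or unknotted tori in $\R^3$.
The space of spheres in $\R^3$ is contractible \cite{Hatcher}, so the argument for Theorem~\ref{thm:spheres} gives nothing there.
The torus of revolution realizes both trees with two edges, so the argument for Theorem~\ref{thm:genus} gives nothing either.
We also make no claim about stability.
In particular, we do not decide whether there are non-round \emph{local minimizers} among the hyperspheres in $\R^4$.
\end{remark}

\appendix

\section{A family of spheres}\label{app:family}

Let $\cC(D^n)$ be the concordance group, which consists of the diffeomorphisms of $D^n\times[0,1]$ that fix a neighborhood of $D^n\times\{0\}\cup\partial D^n\times[0,1]$.
We use the following known result.

\begin{theorem}[Nontrivial concordances]\label{thm:wat}
Let $d=2$ if $n=3$, and let $d=2(n-3)$ if $n\ge4$. Then $\pi_d(B\cC(D^n))\otimes\Q\ne0$.
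\end{theorem}

Indeed, Watanabe's surgery on trivalent graphs with four vertices gives a nonzero element of $\pi_{2(j-3)}(B\Diff_\partial(D^j))\otimes\Q$ for each $j\ge4$; see \cite{Wat} and the account in \cite[Section~1]{BW}.
Botvinnik and Watanabe \cite{BW} lift these elements to $B\cC(D^j)$, which covers the case $n\ge4$.
For $n=3$ one uses the fibration $\Diff_\partial(D^4)\to\cC(D^3)\to\Diff_\partial(D^3)$, whose base is contractible \cite{Hatcher}.

\begin{proof}[Proof of Lemma~\ref{lem:family}]
Convex combinations of flat-topped bodies are flat-topped, so the homotopy class of $a_B$ does not depend on $B$.
We fix a smooth $B$ that agrees with $H$ in $2U$.
By Section~\ref{sec:homotopy}, we may work with smooth hypersurfaces.

Let $G$ be the group of diffeomorphisms of $B$ with compact support in $B\cap U$.
It is a model for $\cC(D^n)$.
Let $Y$ be the space of embeddings $B\to\R^{n+1}$ that map $B\cap U$ into $U$ and agree with the inclusion outside a compact subset of $B\cap U$.
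The space $Y$ is weakly contractible.
To see this, take a compact family in $Y$ with supports in a closed ball $U'\subset U$ centered at the origin.
Let $\psi_t$ be the flow of $-\chi e_{n+1}$, where $\chi\in C_c^\infty(U)$ is nonnegative and positive on $U'$.
For large $t$, the set $\psi_t(B)\subset B$ misses $U'$.
So precomposition with $\psi_t$ deforms the family to a constant one.

We now show that $\cX$ is weakly equivalent to $BG$; compare \cite[Appendix]{Hatcher} for $n=2$.
By isotopy extension and the disk theorem, $\cX$ is the base of the principal bundle
\[
\Diff^+(B)\longrightarrow\Emb^+(B,\R^{n+1})\longrightarrow\cX .
\]
Fix $q\in\partial B\setminus\overline U$.
The derivative at $q$ is a weak equivalence from $\Emb^+(B,\R^{n+1})$ to $GL^+(n+1)$.
The $1$-jet at $q$ fibers $\Diff^+(B)$ over the space of positive frames along $\partial B$ that are adapted to the boundary.
The fiber is weakly equivalent to $G$, since $B\setminus U$ is a half-disk neighborhood of $q$ in $B$.
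Forgetting the foot point is a homotopy equivalence from this space of frames to $GL^+(n+1)$; for a round ball, both spaces retract to $SO(n+1)$.
So $G$ is the homotopy fiber of $\Diff^+(B)\to\Emb^+(B,\R^{n+1})$.
As $Y$ is weakly contractible, the inclusion of pairs gives isomorphisms
\[
\pi_i(BG)\cong\pi_i(Y,G)\longrightarrow\pi_i\big(\Emb^+(B,\R^{n+1}),\Diff^+(B)\big)\cong\pi_i(\cX).
\]
The inclusion is equivariant, so these isomorphisms are induced by a map of homotopy quotients $BG\to\cX$.

Placing two concordances side by side defines a homomorphism $G\times G\to G$.
Its restrictions to the factors are homotopic to the identity through homomorphisms.
Thus $BG$ is a connected $H$-space, and its rational Hurewicz homomorphism is injective \cite[Appendix]{MM}.
By Theorem~\ref{thm:wat}, there is a map $e\colon(D^d,\partial D^d)\to(Y,G)$ whose class has nonzero image in $H_d(\cX;\Q)$.
Choose $\omega$ so that it pairs nontrivially with this image, and put $\varGamma_z:=e(z)(\partial B)\cap U$.
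For $z\in\partial D^d$ this is the flat disk, so the family descends to $S^d=D^d/\partial D^d$.
\end{proof}

\section{A local energy bound}\label{app:local}

\begin{lemma}
Inequality \eqref{eq:quantum} holds for every closed, connected $C^1$-surface $\Sg\subset\R^3$ and every $\xi\in\Sg$.
\end{lemma}
\begin{proof}
We start with a Morrey estimate in the spirit of \cite{SvdM,Blatt}.
Let $u$ be a $C^1$-function on a planar disk with $|\nabla u|\le1$ whose graph has energy $E$.
The integrand of \eqref{eq:E} is comparable to
\[
|u(y)-u(x)-\nabla u(x)\cdot(y-x)|^p\,|y-x|^{-2p}.
\]
Hence every subdisk $D_r$ of radius $r$ contains a point $x$ whose Taylor polynomial $\ell_x$ satisfies $\int_{D_r}|u-\ell_x|^p\le CEr^{2p-2}$.
By Campanato's criterion, the Hölder seminorm of $\nabla u$ with exponent $1-4/p$ is at most $CE^{1/p}$ on the concentric disk of half the radius.

Next we move to a point near which $\rho$ is almost minimal.
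Starting from $\xi$, pass from a point $\zeta$ to a point $\zeta'\in\Sg\cap B(\zeta,4\rho(\zeta))$ with $\rho(\zeta')<\rho(\zeta)/2$ for as long as this is possible.
Since $\min\rho>0$, the process stops at some $\zeta$ with $\rho(\zeta)\le\rho(\xi)$ and $|\zeta-\xi|\le8\rho(\xi)$.
As $p>4$, it suffices to bound the energy in $B(\zeta,4\rho(\zeta))$ from below by $c\,\rho(\zeta)^{4-p}$.
By translation and scaling we may assume that $\zeta=0$, that $\rho(0)=1$, and that $\rho\ge1/2$ on $\Sg\cap B(0,4)$.

Suppose that there is a sequence of such surfaces whose energy in $B(0,4)$ tends to zero.
After rotating them, they have the same tangent plane $T$ at $0$.
By the Morrey estimate, patches of a fixed small radius centered in $B(0,3)$ subconverge in $C^1$ to flat disks.
By Fatou's lemma, the energy between any such disk and the one at $0$ vanishes, so all limit disks lie in $T$.
Thus the patch at $0$ continues to a graph over $T\cap B(0,5/2)$ that tends to zero in $C^1$.
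Moreover, all points of the surface in $B(0,2)$ have distance $o(1)$ from this graph.
Since $\rho\ge1/2$, they eventually lie on it.
Then the oscillation of $\nu$ in $B(0,2)$ tends to zero, which contradicts $\rho(0)=1$.
\end{proof}

\end{document}
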